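\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,esint}
\usepackage[margin=28mm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Global Classical Solutions for Chemotaxis Models\\ with a Non-Diffusing Signal and Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Keller--Segel model in which diffusing cells follow and consume a signal that does not diffuse. We write the chemotactic flux in terms of a chemical free energy and derive local dissipation identities by means of multipliers. For a class of sensitivities that includes constant and weakly singular ones, we prove that classical solutions are global and bounded in every dimension $d\ge 2$, and that they converge to a constant state. In two dimensions we obtain the same conclusions for the logarithmic sensitivity, that is, for the hyperbolic--parabolic system of Othmer--Stevens and Levine--Sleeman. The results hold in any smooth bounded domain, with no restriction on the size of the data and no logistic damping.
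\end{abstract}

\section{Introduction}

During tumor-induced angiogenesis, cells move along gradients of substances that are bound to the surrounding tissue, and degrade them as they go \cite{AC}. Such a signal is essentially immobile. The basic continuum model for the cell density $n$ and the signal concentration $c$ is
\begin{subequations}\label{KS}
\begin{align}
\pd_t n&=\Delta n-\div\big(n\chi(c)\nabla c\big),\label{KS:n}\\
\pd_t c&=-nf(c),\label{KS:c}
\end{align}
\end{subequations}
where $\chi$ is the sensitivity and $f$ is the consumption rate. It goes back to the work of Keller and Segel on bacterial bands \cite{KS}, and it also describes reinforced random walks \cite{LS,OS}. The two standard choices are
\begin{equation}\label{examples}
\text{(a)}\ \ \chi(c)=\chi_0,\ f(c)=c,\qquad\qquad
\text{(b)}\ \ \chi(c)=\frac{\chi_0}{c},\ f(c)=c,
\end{equation}
with a constant $\chi_0>0$. In case (b) the substitution $\bm q=-\chi_0\nabla\log c$ gives the hyperbolic--parabolic system
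\begin{equation}\label{HP}
\pd_t n-\div(n\bm q)=\Delta n,\qquad \pd_t\bm q=\chi_0\nabla n .
\end{equation}

Equation \eqref{KS:c} has no smoothing effect, so steep signal gradients can persist and later concentrate the cells. The question is whether this leads to blow-up. In one dimension there is a large-data theory \cite{FFH,LPZ}. Friedman and Tello \cite{FT} proved local solvability, and stability under structural conditions. Corrias, Perthame and Zaag \cite{CPZ1,CPZ2} constructed global weak solutions from an entropy. For models of type (a) they obtained higher integrability in two dimensions, and in higher dimensions for data that are small in $L^{d/2}$. The global regularity results for \eqref{HP} in two or three dimensions require a norm or an energy of the data to be small; see \cite{LLZ,PWZ,WWZ}. To the best of our knowledge, global regularity for large data has remained open for (a) when $d\ge3$, and for (b) already when $d=2$. We settle these two problems.

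Our formulation resembles the treatment of chemotaxis by Lam and Wu \cite{LW}. In their Navier--Stokes--Cahn--Hilliard models, diffusion and taxis come from a single chemical free energy $N$. The flux is a mobility times the gradient of a derivative of $N$. That derivative also serves as a Lagrange multiplier for the balance law, which gives a dissipation inequality on every subvolume. In two dimensions they then combine the $H^1$-bound contained in the energy with a limiting Sobolev inequality to obtain strong solutions. For \eqref{KS} we use the free energy
\[
N=n\log n-n-n\varphi,\qquad \varphi=\int_1^c\chi(\xi)\,d\xi .
\]
The resulting global entropy is that of \cite{CPZ1}, and the variable $e^{N_n}=ne^{-\varphi}$ is classical \cite{CPZ2,FT}. There are two new steps.

The first is to localize the entropy in space but not in time. The dissipation in a ball is integrated over the whole remaining lifespan, so that it accounts for all signal gradients stored in the ball. We show that at small scales this quantity is controlled by the consumption at the center of the ball alone. The second step is a planar Gagliardo--Nirenberg inequality with the weight $e^{\varphi}$. Its leading constant depends on $\varphi$ only through $\norm{\nabla\varphi}_{L^2}$, even if this norm is large and concentrated.

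For a \emph{diffusing} signal, where $\Delta c$ is added to \eqref{KS:c}, large-data regularity was recently proved by Shi, Wang and Yang \cite{SWY1,SWY2}. The ideas of examining the terminal value of the signal at a possible singular point, and of using a localized entropy, appear in their work. Their argument uses the heat-kernel representation of the signal, which has no counterpart for \eqref{KS}.

The paper is organized as follows.
\begin{itemize}
\item Section \ref{sec:energy} derives the dissipation identities.
\item Section \ref{sec:main} contains the assumptions, the local theory and the main results.
\item Section \ref{sec:alld} proves Theorem \ref{thm:alld}, which covers (a) for all $d\ge2$.
\item Section \ref{sec:2d} proves Theorem \ref{thm:2d}, which covers (b) for $d=2$.
\end{itemize}

\section{Free energy formulation}\label{sec:energy}

\subsection{Balance laws}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain with smooth boundary and outer normal $\bm\nu$. For a positive classical solution of \eqref{KS}, set
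\[
g=\chi f,\qquad \gamma=\frac{g'}{2\chi g},\qquad a=e^{\varphi},\qquad P=e^{N_n}=\frac na .
\]
Here $g$ and $\gamma$ are functions of $c$. The system, with its no-flux condition, becomes
\begin{equation}\label{balance}
\pd_tn=\div\bm j,\qquad \pd_t\varphi=-gn,\qquad \bm j\cdot\bm\nu=0\ \text{ on }\pd\Omega,
\end{equation}
where $\bm j=n\nabla N_n=a\nabla P=\nabla n-n\nabla\varphi$. In terms of $P$,
\begin{equation}\label{eq:P}
a\,\pd_tP=\div(a\nabla P)+gn\,aP,\qquad \pd_ta=-gn\,a,\qquad \pd_{\bm\nu}P=0\ \text{ on }\pd\Omega .
\end{equation}

\subsection{Energy identities}

Define the stored energy and the dissipation by
\[
s=\frac{|\nabla\varphi|^2}{2g},\qquad \D=\frac{|\nabla n|^2}{n}+\gamma\,n|\nabla\varphi|^2 .
\]
Since $\nabla g=2\gamma g\nabla\varphi$, the second equation in \eqref{balance} gives
\[
\pd_ts=-\nabla\varphi\cdot\nabla n-\gamma\,n|\nabla\varphi|^2 .
\]
Let $\eta=\eta(x)$ be a smooth cutoff and put $n_\eta(t)=\int_\Omega\eta^2n\big/\int_\Omega\eta^2$. We use $\eta^2\log(n/n_\eta)$ as the multiplier for the mass balance. By the choice of $n_\eta$,
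\[
\frac{d}{dt}\int_\Omega\eta^2n\log\frac n{n_\eta}=\int_\Omega\eta^2\,\pd_tn\,\log\frac n{n_\eta}.
\]
After an integration by parts the terms $\nabla\varphi\cdot\nabla n$ cancel, and we obtain
\begin{equation}\label{local}
\frac{d}{dt}\int_\Omega\eta^2\Big(n\log\frac{n}{n_\eta}+s\Big)+\int_\Omega\eta^2\D
=-2\int_\Omega\eta\log\frac{n}{n_\eta}\;\bm j\cdot\nabla\eta .
\end{equation}
Note that $\int_\Omega\eta^2n\log(n/n_\eta)\ge0$ by Jensen's inequality. We write $\bar u$ for the mean of $u$ over $\Omega$. The mean $\bar n$ is conserved, and $\eta=1$ gives
\begin{equation}\label{global}
\frac{d}{dt}\int_\Omega\Big(n\log\frac n{\bar n}+s\Big)+\int_\Omega\D=0 .
\end{equation}

\section{Setting and main results}\label{sec:main}

\subsection{Problem setting}

Fix $\beta\in(0,1)$. We consider initial data with
\begin{equation}\label{data}
\begin{gathered}
n_0,c_0\in C^{2+\beta}(\overline\Omega),\qquad n_0\ge0,\quad n_0\not\equiv0,\quad c_0>0\ \text{ in }\overline\Omega,\\
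\pd_{\bm\nu}n_0=n_0\chi(c_0)\pd_{\bm\nu}c_0\ \text{ on }\pd\Omega .
\end{gathered}
\end{equation}
A \emph{classical solution} on $[0,T)$ is a pair $n\ge0$, $c>0$ that belongs to $C^{2+\beta,1+\beta/2}(\overline\Omega\times[0,T'])$ for all $T'<T$ and satisfies \eqref{KS}, the no-flux condition and the initial conditions. With $c_*=\max c_0$, we use the following assumptions.
\begin{enumerate}
\item[(A1)] The functions $\chi,f$ are smooth and positive on $(0,\infty)$. On $(0,c_*]$ the quotient $f(c)/c$ is bounded and $g'\ge0$.
\item[(A2)] We have $\int_0^{1}\chi\,dc<\infty$, $g'>0$ on $(0,c_*]$, and $\gamma(c)\to\infty$ as $c\to0$.
\end{enumerate}

\subsection{Preliminaries}

For $x\in\overline\Omega$ let $\Omega_r=\Omega_r(x)=\Omega\cap B_r(x)$. There is $r_0\in(0,\frac12)$ such that the rescaled sets $r^{-1}\Omega_r(x)$, $r\le r_0$, are uniformly Lipschitz. Hence the scaled Poincar\'e, Sobolev and Gagliardo--Nirenberg inequalities hold on $\Omega_r$ with uniform constants. We also use two standard facts.
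\begin{itemize}
\item The Neumann heat kernel $\Gamma$ of $\Omega$ satisfies, for $i,l\in\{0,1\}$ and $t$ in any bounded interval,
\begin{equation}\label{kernel}
|\nabla_x^i\nabla_y^l\Gamma(t,x,y)|\le Ct^{-(d+i+l)/2}e^{-|x-y|^2/(Ct)} .
\end{equation}
\item \emph{Trudinger's inequality} \cite{Tr}: if $d=2$ and $U$ is either $\Omega$ or $\Omega_r$ with $r\le r_0$, then
\begin{equation}\label{trud}
\fint_U\exp\Big|u-\fint_Uu\Big|\le C\exp\big(C\norm{\nabla u}_{L^2(U)}^2\big),\qquad C=C(\Omega).
\end{equation}
\end{itemize}

\begin{lemma}\label{lem:local}
Assume (A1) and \eqref{data}. There is a unique maximal classical solution on an interval $[0,T)$, and $n>0$ for $t>0$. If $T<\infty$, then $n$ is unbounded.
\end{lemma}

\begin{proof}
This is standard, cf.\ \cite{FT}, and we recall the argument. Given $\tilde P\in C^{1+\beta,(1+\beta)/2}$, solve the ordinary differential equation $\pd_tc=-af\tilde P$. Then $c,\nabla c\in C^{\beta,\beta/2}$, with locally Lipschitz dependence on $\tilde P$. Next solve the Neumann problem
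\[
\pd_tP-\Delta P=\nabla\varphi\cdot\nabla\tilde P+ga\tilde P^2 .
\]
By the Schauder estimates \cite{LSU}, the map $\tilde P\mapsto P$ is a contraction for short times. The strong maximum principle gives positivity.

Suppose that $T<\infty$ and $n$ is bounded. Since $f(c)\le Cc$, the signal stays away from zero, and $P$ is bounded. Fix a large $q$ and $t_0<t_1<T$, and let $X=\norm{P}_{L^q(t_0,t_1;W^{2,q})}$. In $L^{2q}(\Omega\times(t_0,t_1))$, the Gagliardo--Nirenberg inequality and the differentiated equation for $c$ give
\[
\norm{\nabla P}\le CX^{1/2},\qquad \norm{\nabla\varphi}\le C(t_0)+C(T-t_0)X^{1/2}.
\]
Maximal regularity yields $X\le C(t_0)(1+X^{1/2})+C(T-t_0)X$. For $t_0$ close to $T$, this bounds $X$ independently of $t_1$. Thus $P$ is bounded in $C^{1+\beta,(1+\beta)/2}$, and then in $C^{2+\beta,1+\beta/2}$. The solution extends beyond $T$, a contradiction.
\end{proof}

From now on $T$ denotes the maximal time. After a shift of time we may assume $n_0>0$. Since $c$ decreases in time, $0<g\le g_0:=g(c_*)$. Hence \eqref{global} gives
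\begin{equation}\label{apriori}
\sup_{t<T}\int_\Omega\big(n|\log n|+s+|\nabla\varphi|^2\big)+\int_0^T\!\!\int_\Omega\D<\infty ,
\end{equation}
also when $T=\infty$.

\subsection{Main results}

\begin{thm}[Global classical solutions in every dimension]\label{thm:alld}
Let $d\ge2$, and assume (A1), (A2) and \eqref{data}. Then \eqref{KS} has a unique global classical solution. The density $n$ is bounded on $\Omega\times(0,\infty)$, and
\[
\norm{n(t)-\bar n}_{L^\infty}+\norm{c(t)}_{L^\infty}\to0\qquad\text{as }t\to\infty .
\]
\end{thm}

\begin{remark}
For $\chi=\chi_0c^{-\alpha}$ and $f=c^\ell$ we have $\gamma=(\ell-\alpha)c^{\alpha-1}/(2\chi_0)$. So Theorem \ref{thm:alld} applies whenever $\alpha<1\le\ell$, for every $\chi_0>0$. This includes \eqref{examples}(a). It also applies to the law $\chi=\chi_0/(1+\alpha c)$, $\alpha>0$, $f=c$, used in \cite{AC}.
\end{remark}

In the plane, (A2) is not needed.

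\begin{thm}[Singular sensitivities in 2D]\label{thm:2d}
Let $d=2$, and assume (A1) and \eqref{data}. Then \eqref{KS} has a unique global classical solution, and $\sup_{t>0}\norm{n(t)}_{L^k}<\infty$ for all $k<\infty$. If $g$ is constant, then $n$ is bounded on $\Omega\times(0,\infty)$ and
\[
\norm{n(t)-\bar n}_{L^\infty}+\norm{\varphi(t)-\bar\varphi(t)}_{L^\infty}\to0\qquad\text{as }t\to\infty .
\]
\end{thm}

\begin{remark}
In case \eqref{examples}(b) we have $g=\chi_0$. So Theorem \ref{thm:2d} gives large-data global regularity for \eqref{HP} with $\bm q$ a gradient, and $e^{\bar nt}c$ tends uniformly to the geometric mean of $c_0$. For $\chi=\chi_0/c$ and $f=c^\ell$, the theorem gives global existence for all $\ell\ge1$. This range is optimal for solutions with $c>0$: if $\ell<1$, the signal vanishes in finite time even for constant data.
\end{remark}

\section{Proof of Theorem \ref{thm:alld}: global solutions in every dimension}\label{sec:alld}

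By (A2), $a$ lies between two positive constants and $\gamma\ge\gamma_0>0$. In particular,
\begin{equation}\label{flux}
|\nabla n|^2+n^2|\nabla\varphi|^2+|\bm j|^2\le Cn\D,\qquad |\nabla\varphi|^2\le Cs .
\end{equation}

\subsection{Scale-invariant quantities}

Fix $t_0\in(0,T)$, and fix $r_1\le r_0$ with $2r_1^2\le T-t_0$. All radii below are at most $r_1$. For $x\in\overline\Omega$ let $m_r(t)=\fint_{\Omega_r}n$, and define
\begin{gather*}
\F(r)=r^{2-d}\Big(\sup_{t_0<t<T}\int_{\Omega_r}s+\int_{t_0}^T\!\!\int_{\Omega_r}\D\Big),\qquad
\W(r)=\int_{t_0}^Tm_r\,dt,\\
\V(r)=\int_{t_0}^T\frac1{m_r}\Big(\fint_{\Omega_r}|n-m_r|\Big)^2dt .
\end{gather*}
The quantity $\F$ is finite by \eqref{apriori}, and $\W$ is finite if $T<\infty$. Clearly $\V\le4\W$. The system and all three quantities are invariant under the rescaling
\[
(n,c)\mapsto(r^2n,c)(x+r\,\cdot\,,r^2\,\cdot\,),
\]
so we prove the estimates at unit scale.

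In Section \ref{sec:est}, constants $C$ depend only on $\Omega,\chi,f,c_*$ and on the indicated parameters. \emph{They do not depend on $t_0$.} Constants $K$ may also depend on the solution on $[t_0,t_0+r_1^2]$, where it is smooth and positive. Neither kind depends on $x$ or $r$. In a term $Kr^2$, the radius is always the original one.

\subsection{A priori estimates}\label{sec:est}

\paragraph{First estimate.} We begin with a Caccioppoli inequality over the whole interval $(t_0,T)$.

\begin{lemma}\label{lem:cacc}
For every $\eps>0$,
\[
\F(r)\le\eps\,\F(2r)+C_\eps\V(2r)+Kr^2 .
\]
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$, $\eta=1$ on $B_1$ and $|\nabla\eta|^2\le C\eta$. By \eqref{flux}, the right-hand side of \eqref{local} is at most
\[
\frac12\int_\Omega\eta^2\D+C\int_\Omega\eta\,n\log^2\frac n{n_\eta}.
\]
We claim that, at each time,
\begin{equation}\label{logsq}
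\int_\Omega\eta\,n\log^2\frac n{n_\eta}\le\eps\int_{\Omega_2}\frac{|\nabla n|^2}{n}+\frac{C_\eps}{m_2}\norm{n-m_2}_{L^1(\Omega_2)}^2 .
\end{equation}
By homogeneity we may assume $m_2=1$. Norms are taken on $\Omega_2$. The left-hand side is at most
\[
2\log^2n_\eta\int_\Omega\eta n+2\int_{\Omega_2}n\log^2n .
\]
We have $\int\eta n\le C\sqrt{n_\eta}$ and $\sqrt\xi\log^2\xi\le C(\xi-1)^2$ for $\xi>0$. So the first term is at most $C(n_\eta-1)^2\le C\norm{n-1}_{L^1}^2$.

For the second term put $u=\sqrt n-1$. Since $\fint n=1$, we have $\norm u_{L^2}\le C$ and, by Poincar\'e's inequality, $\norm{u}_{L^2}\le C\norm{\nabla u}_{L^2}$. The Gagliardo--Nirenberg inequality then gives $\int|u|^{2+4/d}\le C\norm{\nabla u}_{L^2}^2$. For any $\eps',\eps''>0$,
\[
n\log^2n\le\eps'|u|^{2+4/d}+C_{\eps'}u^2,\qquad
\norm u_{L^2}^2\le\eps''\norm{\nabla u}_{L^2}^2+C_{\eps''}\norm u_{L^1}^2 .
\]
As $|u|\le|n-1|$, this proves \eqref{logsq}.

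Now integrate \eqref{local} from $t_0$. In the original variables the initial term is at most $Kr^d$, which becomes $Kr^2$ after scaling.
\end{proof}

\paragraph{Second estimate.} The quantity $\F$ decays if the signal is almost exhausted, or if little of it will still be consumed.

\begin{lemma}\label{lem:decay}
There are $\theta,\delta\in(0,1)$, depending only on $\Omega,\chi,f,c_*$, with the following property. If
\begin{equation}\label{alternatives}
\gamma\ge\delta^{-1}\ \text{ in }\Omega_r\times(t_0,T)\qquad\text{or}\qquad\W(r)\le\delta,
\end{equation}
then $\F(\theta r)\le\theta^{1/2}\F(r)+Kr^2$.
\end{lemma}

\begin{proof}
Let $\theta=2^{-l}$, with $l\ge3$ to be chosen. We first show that, for $\delta=\delta(\theta)$ small enough,
\begin{equation}\label{Vdecay}
\V(\varrho)\le C\varrho\,\F(1)+Kr^2\qquad\text{for }\theta\le\varrho\le\tfrac14,
\end{equation}
with $C$ independent of $\theta$.

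\emph{Step 1: comparison with the heat equation.} The interval $(t_0,t_0+1)$ contributes at most $Kr^2$ to $\V(\varrho)$. Cover the rest of $(t_0,T)$ by intervals $I=(t_1-1,t_1)$ whose extensions $I'=(t_1-2,t_1)$ lie in $(t_0,T)$ and have bounded overlap. For one such interval set
\[
\G(t)=\int_{\Omega_1}\D,\qquad G=\int_{I'}\G,\qquad M=\int_{I'}\int_{\Omega_1}n,
\]
and
\[
\mu(t)=\int_{\Omega_{3/4}}n,\qquad B(t)=\int_{\Omega_{3/4}}n|\nabla\varphi| .
\]
Let $k$ be the mean of $n$ over $\Omega_1\times I'$, which is comparable to $M$. By \eqref{flux}, the $L^1(\Omega_1\times I')$-norms of $\nabla n$ and $\bm j$ are at most $C\sqrt{MG}$. By \eqref{balance}, the same bound holds for the variation in time of $\int_\Omega\eta n$, for any fixed $\eta\in C_c^\infty(B_1)$. Together with Poincar\'e's inequality, this gives
\begin{equation}\label{ppoinc}
\norm{n-k}_{L^1(\Omega_1\times I')}\le C\sqrt{MG},\qquad\sup_{I'}\mu\le C(M+\sqrt{MG}) .
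\end{equation}

Let $\zeta$ be a cutoff supported in $B_{3/4}\times(t_1-2,t_1]$ and equal to one on $B_{1/2}\times(t_1-\frac32,t_1]$. For every smooth $\psi$, the function $v=\zeta(n-k)$ satisfies
\[
\int_\Omega\big(\pd_tv\,\psi+\nabla v\cdot\nabla\psi\big)
=\int_\Omega\zeta n\nabla\varphi\cdot\nabla\psi
+\int_\Omega\Big[(n-k)(\nabla\zeta\cdot\nabla\psi+\psi\,\pd_t\zeta)-\psi\,\bm j\cdot\nabla\zeta\Big].
\]
By Duhamel's formula, $v=e+h$, where $e$ and $h$ correspond to the first and second integral on the right. The sources of $h$ are supported at a fixed distance from $\Omega_{1/4}\times I$. So \eqref{kernel} and \eqref{ppoinc} give
\[
|h|+|\nabla h|\le C\sqrt{MG}\ \text{ in }\Omega_{1/4}\times I,\qquad
\norm{e(t)}_{L^1}\le C\int_{t_1-2}^t(t-t')^{-1/2}B(t')\,dt' .
\]
Hence, for $t\in I$,
\[
\omega(t):=\fint_{\Omega_\varrho}|n(y,t)-k-h(x,t)|\,dy\le C\varrho\sqrt{MG}+C_\theta\norm{e(t)}_{L^1}.
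\]

Let $V(t)$ be the integrand of $\V(\varrho)$. Then $V\le4\min(m_\varrho,\omega^2/m_\varrho)\le4\omega$. Fix $\lambda>0$, independent of $\theta$, such that $G\le\lambda M$ implies $|h|\le k/2$ in $\Omega_{1/4}\times I$. In that case $V\le16\omega^2/k$. This is clear if $m_\varrho\ge k/4$, and otherwise $\omega\ge k/4$ and $V\le k$. If $G>\lambda M$, we use $V\le4\omega$ and $\sqrt{MG}\le CG$. By Young's convolution inequality, we obtain in both cases
\begin{equation}\label{slab}
\int_IV\,dt\le C\varrho\,G+C_\theta R,\qquad
R=\begin{cases}M^{-1}\norm B_{L^{3/2}(I')}^2&\text{if }G\le\lambda M,\\[2pt]
\norm B_{L^1(I')}&\text{if }G>\lambda M.\end{cases}
\end{equation}

\emph{Step 2: the drift term.} Under the first alternative in \eqref{alternatives} we have $B^2\le\delta\mu\G$. If $G\le\lambda M$, then $\mu\le CM$ and $R\le C\delta G$. Otherwise $R\le\sqrt{\delta MG}$. In both cases
\begin{equation}\label{R1}
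R\le C\sqrt\delta\,G .
\end{equation}

For the second alternative, let $L\ge1$ and let $\vartheta(t)$ be the integral of $n$ over $\Omega_{3/4}\cap\{n>LM\}$. By \eqref{flux},
\[
B\le CLM\F(1)^{1/2}+C(\vartheta\G)^{1/2}.
\]
The embedding $W^{1,1}\subset L^{d/(d-1)}$ and Chebyshev's inequality give
\[
\vartheta\le C(\mu+\G)\Big(\frac{\mu}{LM}\Big)^{1/d}.
\]
If $G\le LM$, then $\mu\le C\sqrt LM$ by \eqref{ppoinc}. If $G>LM$, then $\int_{I'}\vartheta\le M\le G/L$. So in all cases
\[
\int_{I'}\vartheta\le CL^{-1/(2d)}(M+G).
\]
When $G\le\lambda M$, we also have $\vartheta\le CM$. Therefore
\[
\norm{(\vartheta\G)^{1/2}}_{L^{3/2}}^2\le\norm\vartheta_{L^3}G\le CL^{-1/(6d)}MG .
\]
When $G>\lambda M$, we have $\norm{(\vartheta\G)^{1/2}}_{L^1}\le CL^{-1/(4d)}G$ and
\[
LM\F(1)^{1/2}\le CL\big(MG\F(1)\big)^{1/2}\le L^{-1}G+CL^3M\F(1).
\]
In both cases
\begin{equation}\label{R2}
R\le CL^{-1/(6d)}G+CL^3M\F(1).
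\end{equation}

\emph{Step 3: summation.} The sums of $G$ and $M$ over all intervals are at most $C\F(1)$ and $C\W(1)$, respectively. By \eqref{R1} or \eqref{R2}, the sum of the terms $C_\theta R$ in \eqref{slab} is at most
\[
C_\theta\big(\sqrt\delta+L^{-1/(6d)}+L^3\delta\big)\F(1).
\]
We choose $L$ and then $\delta$ so that this is at most $\theta\F(1)$. This proves \eqref{Vdecay}.

Finally, iterate Lemma \ref{lem:cacc} with $\eps=\frac14$:
\[
\F(\theta)\le4^{2-l}\F(\tfrac14)+C\sum_{i=1}^{l-2}4^{-i}\V(2^i\theta)+Kr^2\le C\theta\F(1)+Kr^2 .
\]
Since $C$ is independent of $\theta$, we can fix $\theta$ with $C\theta\le\theta^{1/2}$.
\end{proof}

\paragraph{Third estimate.} We now bound the local mass by the density at the center. The proof uses Moser's logarithmic argument \cite{Moser}. It works for the time-dependent weight $a$ because $\pd_ta\le0$.

\begin{lemma}\label{lem:point}
Let $T<\infty$. For every $\eps>0$,
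\[
\W(r)\le\eps\,(\F+\W)(4r)+C_\eps\int_{t_0}^Tn(x,t)\,dt .
\]
\end{lemma}

\begin{proof}
Take $\eta$ as in Lemma \ref{lem:cacc}, and now let $\mu(t)=\int_\Omega\eta n$. Given $\tau\in(0,1)$, divide $(t_0,T)$ into intervals $I$ with lengths in $[\tau,2\tau]$. Put
\[
Z_I=\int_I\int_{\Omega_4}(n+\D),\qquad\mu_I=\inf_I\mu .
\]
By \eqref{balance} and \eqref{flux}, $\sup_I\mu\le\mu_I+CZ_I$. It suffices to show that
\begin{equation}\label{lower}
\mu_I>Z_I\quad\Longrightarrow\quad\mu_I\le C_\tau\,n(x,t)\ \text{ for all $t$ in the second half $I^+$ of $I$.}
\end{equation}
Indeed, we then have $\int_I\mu\le C\tau Z_I+C_\tau\int_In(x,t)\,dt$ for every $I$. Summing over $I$ and taking $\tau$ small proves the lemma.

Assume $\mu_I>Z_I$ and let $\kappa\in(0,1)$. For $t\in I$ outside a set of measure at most $\kappa$, we have $\int_{\Omega_4}(n+\D)\le\mu_I/\kappa$. At these times
\[
\norm n_{L^{d/(d-1)}(\Omega_2)}\le C\mu_I/\kappa,\qquad\int_{\Omega_2}n\ge\mu_I .
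\]
Since $P$ is comparable to $n$, H\"older's inequality gives
\begin{equation}\label{measure}
|\{P(\cdot,t)\ge k\}\cap\Omega_2|\ge\kappa^d/C,\qquad\text{where }k=\mu_I/C .
\end{equation}

For $L\ge2$ define
\[
v=\Phi(P)=\Big(\log\frac{k}{P+e^{-L}k}\Big)_+\in[0,L].
\]
We have $\Phi'\le0$, and $\Phi''\ge(\Phi')^2$ in the sense of distributions. By \eqref{eq:P} and $\pd_ta\le0$,
\begin{equation}\label{sub}
\pd_t(av)\le a\,\pd_tv\le\div(a\nabla v)-a|\nabla v|^2
\end{equation}
weakly, with the natural boundary condition. Testing with the square of a spatial cutoff gives $\int_I\int_{\Omega_3}|\nabla v|^2\le CL$. The function $v$ vanishes on the set in \eqref{measure}. We use Poincar\'e's inequality at the times when \eqref{measure} holds, and $v\le L$ at the other times. This gives
\[
\int_I\int_{\Omega_3}v^2\le C_\kappa L+C\kappa L^2 .
\]
Since $\pd_t(av^q)\le a\,\pd_t(v^q)$ for all $q\ge2$, \eqref{sub} yields the usual energy inequalities for the powers of $v$. Their constants depend on $a$ only through its upper and lower bounds. Moser's iteration therefore gives
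\[
\sup_{\Omega_1\times I^+}v^2\le C_\tau\int_I\int_{\Omega_3}v^2\le C_\tau(C_\kappa L+C\kappa L^2).
\]
Choose $\kappa=\kappa(\tau)$ and then $L=L(\tau)$ so that the right-hand side is at most $L^2/4$. Then $P\ge(e^{-L/2}-e^{-L})k$ in $\Omega_1\times I^+$, which proves \eqref{lower}.
\end{proof}

\subsection{Exclusion of blow-up}

Suppose that $T<\infty$. We show that, for some constant $K$,
\begin{equation}\label{morrey}
\int_{\Omega_r(x)}|\nabla\varphi(t)|^2\le Kr^{d-3/2}\qquad\text{for all }x\in\overline\Omega,\ r>0,\ t<T .
\end{equation}
By \eqref{apriori}, compactness of $\overline\Omega$ and smoothness before $T$, it suffices to prove the following. For each $x_0\in\overline\Omega$ there is $t_0<T$ such that $\F(r)\le Kr^{1/2}$ for all small $r$ and all centers near $x_0$. Since $c$ decreases in time, the limit $c_T=\lim_{t\to T}c(x_0,t)$ exists.

\emph{Case 1: $c_T=0$.} By (A2) and continuity, there are $t_0<T$ and a neighborhood $U$ of $x_0$ on which $c(\cdot,t_0)$ is so small that $\gamma\ge\delta^{-1}$ in $U\times(t_0,T)$. Lemma \ref{lem:decay} applies at all small radii and all centers near $x_0$. Iterating it gives $\F(r)\le Kr^{1/2}$.

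\emph{Case 2: $c_T>0$.} By \eqref{KS:c},
\[
\int_0^Tn(x_0,t)\,dt=\int_{c_T}^{c_0(x_0)}\frac{d\xi}{f(\xi)}<\infty .
\]
Given $\eps_0>0$, choose $t_0$ with $\int_{t_0}^Tn(x_0,t)\,dt\le\eps_0$. Let $Y=\F+\W$, centered at $x_0$, and note that $Y(r)\le CY(2r)$. Lemmas \ref{lem:cacc} and \ref{lem:point}, together with $\V\le4\W$, give for all $\eps,\eps'\in(0,1)$
\[
Y(r)\le C\eps\,Y(8r)+C_\eps\big(\eps'\,Y(8r)+C_{\eps'}\eps_0\big)+Kr^2 .
\]
Fixing $\eps$ and then $\eps'$, we get $Y(r)\le\frac12Y(8r)+C\eps_0+Kr^2$. Hence
\[
\limsup_{r\to0}Y(r)\le C\eps_0,
\]
with $C$ independent of $t_0$ and $\eps_0$. So we can fix a small $r$ with $Kr^2\le\eps_0$ such that $(\F+\W)(r)\le C\eps_0$ for every center in $\overline\Omega\cap B_r(x_0)$.

Fix such a center. Poincar\'e's inequality for $\sqrt n$ gives
\[
|\sqrt{m_{\theta\varrho}}-\sqrt{m_\varrho}|^2\le C\varrho^{2-d}\int_{\Omega_\varrho}\D,
\]
and therefore
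\begin{equation}\label{Wstep}
\W(\theta\varrho)^{1/2}\le\W(\varrho)^{1/2}+C\F(\varrho)^{1/2}.
\end{equation}
Suppose that $\W(\theta^ir)\le\delta$ for all $i<l$. Then Lemma \ref{lem:decay} gives $\F(\theta^ir)\le C\theta^{i/2}\eps_0$ for all $i\le l$. Summing \eqref{Wstep}, we find $\W(\theta^lr)\le C\eps_0$ with $C$ independent of $l$. We choose $\eps_0$ at the outset so that $C\eps_0\le\delta$. By induction, the decay of $\F$ holds for all $l$. This completes the proof of \eqref{morrey}.

By \eqref{morrey}, $\fint_{\Omega_r}|\nabla\varphi|\le Kr^{-3/4}$. Combining this with \eqref{kernel} on dyadic annuli, we obtain
\begin{equation}\label{kato}
\int_\Omega|\nabla_y\Gamma(t',x,y)|\,|\nabla\varphi(y,t)|\,dy\le K(t')^{-7/8}\qquad\text{for }0<t'\le1 .
\end{equation}
Duhamel's formula for \eqref{balance} reads
\begin{equation}\label{duhamel}
n(x,t)=\int_\Omega\Gamma(\tau,x,y)\,n(y,t-\tau)\,dy+\int_0^\tau\!\!\int_\Omega\nabla_y\Gamma(t',x,y)\cdot(n\nabla\varphi)(y,t-t')\,dy\,dt' .
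\end{equation}
For $\tau\le\min(1,t)$ it follows that
\[
\norm{n(t)}_{L^\infty}\le C\tau^{-d/2}\norm{n_0}_{L^1}+K\tau^{1/8}\sup_{t'\le t}\norm{n(t')}_{L^\infty}.
\]
Fixing $\tau$ small shows that $n$ is bounded on $[0,T)$. This contradicts Lemma \ref{lem:local}, so $T=\infty$.

\subsection{Boundedness and convergence}

By \eqref{eq:P}, $\min P$ is nondecreasing in time. So $n$ has a positive lower bound, and $c\to0$ uniformly by \eqref{KS:c}. For large $t_0$, the first alternative in \eqref{alternatives} therefore holds everywhere. Lemmas \ref{lem:cacc} and \ref{lem:decay} did not use that $T$ is finite. Hence \eqref{morrey} and \eqref{kato} hold for all times, and $n$ is bounded on $\Omega\times(0,\infty)$.

Next, $g(c)\to0$ as $c\to0$. Indeed, $g$ is monotone and $\int_0^1g/f<\infty$, while $\int_0^11/f=\infty$. Thus
\[
\norm{\nabla\varphi(t)}_{L^2}^2\le2\norm{g(c(t))}_{L^\infty}\int_\Omega s\to0 .
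\]
For fixed $\tau$, the last term in \eqref{duhamel} then tends to zero uniformly in $x$ as $t\to\infty$, by \eqref{kernel}, \eqref{kato} and dominated convergence. The first term tends to $\bar n$ as $\tau\to\infty$, uniformly in $x$ and $t$. The proof of Theorem \ref{thm:alld} is complete. \qed

\section{Proof of Theorem \ref{thm:2d}: singular sensitivities in two dimensions}\label{sec:2d}

Now $\gamma$ may vanish identically and $a$ has no a priori lower bound. In this section, constants may depend on the initial data but not on $t$. Set
\[
b=e^{\varphi-\bar\varphi},\qquad Q=\frac nb,\qquad\sigma=gn-\overline{gn}\le g_0n .
\]
Then \eqref{balance} becomes
\begin{equation}\label{eq:Q}
b\,\pd_tQ=\div(b\nabla Q)+\sigma bQ,\qquad\pd_tb=-\sigma b,\qquad\pd_{\bm\nu}Q=0\ \text{ on }\pd\Omega .
\end{equation}
By \eqref{apriori} and \eqref{trud},
\begin{equation}\label{weights}
\norm b_{L^q}+\norm{b^{-1}}_{L^q}\le C_q\qquad\text{for all }q<\infty .
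\end{equation}
The bound on $\int n|\log n|$ in \eqref{apriori} gives
\begin{equation}\label{equi}
\omega(r):=\sup_{x\in\overline\Omega,\ t<T}\int_{\Omega_r(x)}n\to0\qquad\text{as }r\to0 .
\end{equation}

\subsection{A weighted Gagliardo--Nirenberg inequality}

By \eqref{trud}, $b$ is a Muckenhoupt weight of the kind considered in \cite{FKS}. Removing it by H\"older's inequality costs some integrability, which a critical estimate cannot afford. We therefore remove it only on balls where all averages of $Q$ are comparable.

\begin{lemma}\label{lem:GN}
For $k\ge2$ and $0<r_1\le r_0$,
\[
\int_\Omega n\,bQ^k\le C_k\,\omega(r_1)\int_\Omega b|\nabla Q^{k/2}|^2+C_{k,r_1}.
\]
\end{lemma}

\begin{proof}
Fix $t$ and put $z=Q^{k/2}$. Let $U=\Omega_r(x)$, $r\le r_1$, be such that
\begin{equation}\label{stop}
r^2\int_Ub|\nabla z|^2\le\int_Ubz^2 .
\end{equation}
With $b_U=\exp\fint_U\log b$, we claim that
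\begin{equation}\label{comparable}
\fint_Ub^2Q^{k+1}\le C_k\fint_UbQ\,\fint_UbQ^k,\qquad
\fint_Ub^2Q^{k+1}\le C_k\,b_U^{1-k}\Big(\fint_UbQ\Big)^{k+1}.
\end{equation}
Both inequalities are invariant under dilations and under multiplication of $b$ or $Q$ by constants. So we may assume $r=1$, $b_U=1$ and $\fint_Ubz^2=1$.

The norm $\norm{\nabla\log b}_{L^2}$ is dilation invariant. By \eqref{trud}, $b$ and $b^{-1}$ are therefore bounded in every $L^q(U)$, $q<\infty$. By \eqref{stop} and H\"older's inequality, $z$ is bounded in $W^{1,p}(U)$ for every $p<2$, and hence in every $L^q(U)$. In particular, $\fint_Ub^2Q^{k+1}\le C_k$ and $\fint_UbQ^{2k-1}\le C_k$. Since
\[
1=\Big(\fint_UbQ^k\Big)^2\le\fint_UbQ\,\fint_UbQ^{2k-1},
\]
we also have $\fint_UbQ\ge1/C_k$. This proves \eqref{comparable}.

For each $x$, \eqref{stop} holds strictly for small $r$, because $z$ is positive and of class $C^1$. Let $r(x)$ be the first radius at which equality holds. If there is no such radius below $r_1$, let $r(x)=r_1$. Put $U=\Omega_{r(x)}(x)$, and recall that $bQ=n$.

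If $r(x)<r_1$, the first inequality in \eqref{comparable} and equality in \eqref{stop} give
\[
\int_Un\,bQ^k\le C_k\,\omega(r_1)\,r(x)^{-2}\int_Ubz^2=C_k\,\omega(r_1)\int_Ub|\nabla z|^2 .
\]
If $r(x)=r_1$, then $b_U^{-1}\le\fint_Ub^{-1}\le C_{r_1}$ by \eqref{weights}. The second inequality in \eqref{comparable} and conservation of mass give $\int_Un\,bQ^k\le C_{k,r_1}|U|$.

By the Besicovitch covering theorem, a subfamily of the sets $U$ covers $\Omega$ with universally bounded overlap. Summing over it proves the lemma.
\end{proof}

\subsection{A priori estimates}

\paragraph{First estimate.} For $k\ge2$, the multiplier $kQ^{k-1}$ in \eqref{eq:Q} gives
\begin{equation}\label{Lk}
\frac d{dt}\int_\Omega bQ^k+\frac{4(k-1)}k\int_\Omega b|\nabla Q^{k/2}|^2=(k-1)\int_\Omega\sigma\,bQ^k .
\end{equation}
We have $\sigma\le g_0n$. Distinguishing $n\ge1$ and $n<1$, we also have $bQ^k\le n\,bQ^k+b^{1-k}$. By \eqref{equi}, we can apply Lemma \ref{lem:GN} with $r_1=r_1(k)$ so small that its gradient term is absorbed. Using \eqref{weights}, we obtain
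\[
\frac d{dt}\int_\Omega bQ^k+\int_\Omega bQ^k\le C_k .
\]
Hence $\int_\Omega bQ^k\le C_k$ for all $k$. By \eqref{weights} and H\"older's inequality,
\begin{equation}\label{nLk}
\sup_{t<T}\big(\norm n_{L^k}+\norm\sigma_{L^k}\big)\le C_k\qquad\text{for all }k<\infty .
\end{equation}

\paragraph{Second estimate.} Let $\tau=\min(1,T/2)$ and $\tau\le t_1<T$. Suppose that a Lipschitz function $v\ge0$ satisfies
\[
b\,\pd_tv\le\div(b\nabla v)+Hbv\quad\text{on }(t_1-\tau,t_1)
\]
weakly, with the natural boundary condition, and that $\sup_t\norm{H}_{L^6}\le C$. We claim that
\begin{equation}\label{moser}
\norm{v(t_1)}_{L^\infty}^2\le C\int_{t_1-\tau}^{t_1}\int_\Omega bv^2 .
\end{equation}
Write $\norm z_b^2=\int_\Omega b(z^2+|\nabla z|^2)$. By \eqref{weights},
\begin{equation}\label{sob}
\norm z_{L^6}\le C\norm z_{W^{1,3/2}}\le C\norm z_b .
\end{equation}
For $z=v^{k/2}$ with $k\ge2$, H\"older's inequality and \eqref{nLk} give
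\[
\frac d{dt}\int_\Omega bz^2+2\int_\Omega b|\nabla z|^2\le k\int_\Omega(|H|+|\sigma|)bz^2\le Ck\,\norm{b^{1/2}}_{L^6}\norm{b^{1/2}z}_{L^2}\norm z_{L^6}.
\]
From this, \eqref{sob} and \eqref{weights} we deduce
\[
\frac d{dt}\int_\Omega bz^2+\norm z_b^2\le Ck^2\int_\Omega bz^2,\qquad
\int_\Omega bz^{5/2}\le C\Big(\int_\Omega bz^2\Big)^{1/4}\norm z_b^2 .
\]
Moser's iteration with the exponents $k=2(5/4)^i$ and cutoffs in time now gives \eqref{moser}.

Taking $v=Q$ and $H=\sigma$, we see that $Q$ is bounded on $\Omega\times[0,T)$. Moreover, $\varphi$ is bounded above and $\bar\varphi(t)\ge\bar\varphi(0)-g_0\bar nt$. So $n=bQ$ is bounded on finite time intervals, and $T=\infty$ by Lemma \ref{lem:local}. Together with \eqref{nLk}, this proves the first assertion of the theorem.

\subsection{Convergence for constant $g$}

In this case $\sigma=g(n-\bar n)$. Since $\norm{n-\bar n}_{L^2}^2\le C\norm{\nabla n}_{L^1}^2\le C\int_\Omega\D$, we have
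\begin{equation}\label{sigmaL2}
\int_0^\infty\norm\sigma_{L^2}^2\,dt<\infty .
\end{equation}
Put
\[
\kappa(t)=\frac{\int_\Omega n}{\int_\Omega b},\qquad
y(t)=\int_\Omega b(Q-\kappa)^2=\int_\Omega bQ^2-\kappa\int_\Omega n .
\]
By \eqref{weights} and \eqref{eq:Q}, $\kappa$ lies between two positive constants, and
\begin{equation}\label{slow}
|\kappa'|+\norm{\pd_t(\kappa b)}_{L^1}\le C\norm\sigma_{L^2}.
\end{equation}
As in \eqref{sob}, $y\le\int_\Omega b(Q-\bar Q)^2\le C\int_\Omega b|\nabla Q|^2$. So \eqref{Lk} with $k=2$ gives $y'+y/C\le C\norm\sigma_{L^2}$, and $y\to0$ by \eqref{sigmaL2}. In particular, $\norm{n-\kappa b}_{L^1}\to0$. By \eqref{slow}, the oscillation of $n$ in $L^1$ over unit time intervals then tends to zero. Now \eqref{sigmaL2} gives $\norm{\sigma(t)}_{L^1}\to0$, and \eqref{nLk} gives $\norm{\sigma(t)}_{L^6}\to0$.

For $t_1\ge1$ let $\eps=t_1^{-1}+\sup_{t\ge t_1-1}\norm{\sigma(t)}_{L^6}$. Since $Q$ is bounded, \eqref{moser} applies to $v=|Q-\kappa(t_1)|+\eps$ with $H=C|\sigma|/\eps$. Letting $t_1\to\infty$, we obtain $\norm{Q(t)-\kappa(t)}_{L^\infty}\to0$.

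Finally, $A=1/b$ satisfies at each point the linear equation
\[
\pd_tA+g\bar nA=gQ .
\]
By \eqref{sigmaL2} and \eqref{slow}, $\kappa'\in L^2(0,\infty)$. It follows that $\norm{A-\kappa/\bar n}_{L^\infty}\to0$. Hence $n=Q/A\to\bar n$ uniformly, and the spatial oscillation of $\varphi-\bar\varphi=-\log A$ tends to zero. The proof of Theorem \ref{thm:2d} is complete. \qed

\section{Conclusion}

Diffusion of the signal is not needed to prevent chemotactic collapse in \eqref{KS}. Under (A1) and (A2), near any point either the signal is exhausted or the remaining consumption is small, and each alternative gives regularity in every dimension. In the plane, the $H^1$-bound on $\varphi$ and the entropy suffice, and this covers the logarithmic sensitivity. The logarithmic case in dimensions $d\ge3$ is not decided here: $a$ may degenerate, $\gamma$ vanishes, and the $H^1$-bound no longer controls the weight $e^\varphi$. Coupling to a fluid driven by the cells is also left open, since stretching of $\nabla\varphi$ adds a term without a sign to \eqref{global}.

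\end{document}
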